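# Laplacian growth and sandpiles on the square lattice: exact convexity of clusters and convex limit shapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the limit shape of the single-source abelian sandpile on $\mathbb Z^2$ is convex. This follows from an exact statement: for every initial mass, the set of toppled sites contains all the lattice points of its convex hull. The same holds for the divisible sandpile and for Propp's rotor-router aggregate, which therefore never has a hole. For an arbitrary periodic growth rule we show that the boundary of the convex hull stays within bounded distance of the cluster. We also prove that the limit shape of the sandpile on a stationary ergodic background is convex. The proofs rest on a cut set principle resembling one that Chen and Kudler-Flam used to solve sandpile growth on the Sierpinski gasket. Our cut sets are obtained from comparing a cluster with its own translates.

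**Contents.**

1. Introduction and main results
2. Cut sets and non-crossing clusters
3. Periodic growth rules: Proof of Theorem 5
4. Homogeneous growth rules: Proofs of Theorems 1, 3, and 4
5. Scaling limits: Proofs of Theorems 2 and 6
6. Open questions

## 1. Introduction and main results

The abelian sandpile, rotor-router aggregation and the divisible sandpile are three deterministic ways of spreading mass from one vertex of a graph. They are called **Laplacian growth models**, after the graph Laplacian
$$\Delta U(x)=\sum_{z\sim x}\big(U(z)-U(x)\big),$$
which records, exactly or approximately, the effect of firing each vertex $x$ a total of $U(x)$ times. The basic problem is to describe the cluster of vertices that the mass reaches. On the Sierpinski gasket, Chen and Kudler-Flam [CK20] solved this problem exactly for the abelian sandpile by exploiting the cut points of the graph.

In this paper we work on $\mathbb Z^2$ and settle a question of a different kind: whether the clusters are convex. We have two motivations.

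1. *The sandpile limit shape.* The single-source sandpile has a scaling limit [PS13], governed by an elliptic equation built from an Apollonian circle packing [LPS16, LPS17]. The region it occupies looks convex in simulations, but little has been proved about that region. It lies between two explicit discs [LP09, FLP10]. The strongest regularity result we know of is that of Aleksanyan and Shahgholian [AS19], who proved that its boundary is Lipschitz. Theorem 2 shows that the region is convex.

2. *The boundary of the rotor-router aggregate.* Levine and Peres proved that this aggregate is asymptotically a disc, and pointed out that their theorem left room for holes [LP08]. Their later bounds [LP09, LP17] confine holes and inlets to an annulus of logarithmic width, without excluding them. Theorem 3 excludes them at every step of the growth.

*Notation.* We write $o$ for the origin, $\mathsf E=\{\pm e_1,\pm e_2\}$, and $\mathbb N_0=\{0,1,2,\dots\}$. For a set $B$ of vertices, $\partial B$ is the set of vertices outside $B$ with a neighbor in $B$. Connectedness in $\mathbb Z^2$ refers to nearest-neighbor edges. The convex hull of $A$ in $\mathbb R^2$ is $\operatorname{conv}(A)$.

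### 1.1. Lattice convexity

A finite set $A\subset\mathbb Z^2$ is **lattice convex** if
$$A=\operatorname{conv}(A)\cap\mathbb Z^2 .$$
Such a set meets every row in an interval. It therefore has no holes: each site outside it is joined to infinity by a horizontal half-line that avoids it.

### 1.2. Growth models and convexity theorems on $\mathbb Z^2$

In each model a mass $m$ is placed at $o$. As in [CK20], the **firing set** $A(m)$ consists of the sites that emit mass, and the **receiving set** $S(m)$ of the sites that receive mass. The initial mass counts as received by $o$.

#### 1.2.1. The abelian sandpile

Fix an integer $h\le 2$. Put $h$ chips on every site and add $m$ chips at $o$. A site with at least four chips **topples** by passing one chip to each neighbor. The process ends after finitely many topplings [FR08, FLP10], and the result does not depend on their order.

**Theorem 1** (Convexity of the sandpile cluster). *For every $h\le2$ and every $m\in\mathbb N$, the sets $A(m)$ and $S(m)$ are lattice convex.*

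For $h=2$ the firing set is known to be a square [FR08]. The classical case is $h=0$.

**Theorem 2** (Convexity of the sandpile limit shape). *Let $h=0$. There is a compact convex set $K\subset\mathbb R^2$, with $0$ in its interior, such that for every $\epsilon\in(0,1)$ and all sufficiently large $m$,*
$$(1-\epsilon)\sqrt m\,K\cap\mathbb Z^2\ \subset\ A(m)\ \subset\ S(m)\ \subset\ (1+\epsilon)\sqrt m\,K .$$
*The set $K$ is the support of the Pegden–Smart scaling limit.*

#### 1.2.2. Rotor-router aggregation

Fix a sequence $\rho_1,\rho_2,\ldots$ in $\mathsf E$ in which each direction occurs infinitely often. Chips are released from $o$ one at a time. The first chip to arrive at a site stays there. The $i$th chip to leave a site $x$ moves to $x+\rho_i$. After $m$ chips have settled, the occupied set is $S(m)$.

In Propp's original model all rotors initially point north and turn clockwise. This is the case where $\rho$ repeats east, south, west, north.

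**Theorem 3** (Convexity of the rotor-router aggregate). *For every such sequence $\rho$ and every $m\in\mathbb N$, the aggregate $S(m)$ is lattice convex. In particular, Propp's aggregate is simply connected at all times.*

*Remark.* No symmetry or periodicity of $\rho$ is needed, but all sites must use the same sequence. If the initial rotors may differ from site to site, seven chips can occupy $o$, its four neighbors, $(2,0)$ and $(0,-2)$, leaving $(1,-1)$ empty.

#### 1.2.3. The divisible sandpile

Here mass is real-valued, and a site holding more than $1$ shares the excess equally among its neighbors. The process converges to a finitely supported state, whose support is within bounded distance of a disc [LP09].

**Theorem 4** (Convexity of the divisible sandpile cluster). *For every real $m>0$, the sets $A(m)$ and $S(m)$ are lattice convex.*

### 1.3. Universality of convexity in two dimensions

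The three models belong to a common class, modeled on the abelian networks of Bond and Levine [BL16].

**Definition 1.1.** Let $\mathbb M$ be $\mathbb N_0$ or $[0,\infty)$. A **growth rule** is a family of nondecreasing functions $f_{x,e}:\mathbb M\to\mathbb M$, indexed by $x\in\mathbb Z^2$ and $e\in\mathsf E$, with $f_{x,e}(0)=0$. It is **$M$-periodic** if $f_{x+t,e}=f_{x,e}$ for all $t\in M\mathbb Z^2$, and **homogeneous** if it is $1$-periodic.

The interpretation is that a site $x$ which has received a total mass $b$ sends a total mass $f_{x,e}(b)$ to $x+e$. A **supersolution** for mass $m$ at $y$ is a function $b:\mathbb Z^2\to\mathbb M$ such that
$$b(x)\ \ge\ \Phi b(x):=m\mathbb 1_y(x)+\sum_{e\in\mathsf E}f_{x-e,e}\big(b(x-e)\big)\qquad(x\in\mathbb Z^2).\tag{1.1}$$

We say that the mass **stabilizes** if there is a finitely supported supersolution. In that case let $a$ be the pointwise infimum of all supersolutions. Since $\Phi$ is monotone, $a$ and $\Phi a$ are both supersolutions, and so $a=\Phi a$. We call $a$ the **intake**, and
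$$u(x)=\sum_{e\in\mathsf E}f_{x,e}(a(x))$$
the **odometer**. For $y=o$ we set $A(m)=\{u>0\}$ and $S(m)=\{a>0\}$. In §2.1 we check that this agrees with §1.2.

Periodic rules include sandpiles on periodic backgrounds, sandpiles on the directed F-lattice and Manhattan lattice, and rotor-router aggregation with periodic initial rotors.

**Theorem 5** (Periodic growth rules). *Suppose that mass $m$ at $o$ stabilizes under an $M$-periodic growth rule. Let $A$ be either $A(m)$ or $S(m)$. Then every point on the boundary of $\operatorname{conv}(A)$ is within $\ell^\infty$-distance $2M$ of $A$.*

For sandpile scaling limits, neither periodicity nor planarity is needed. Let $G$ be a locally finite connected graph on the vertex set $\mathbb Z^2$, whose edges have Euclidean length at most a constant $L$. Let $\eta:\mathbb Z^2\to\mathbb Z$ be a background with $\eta\le\deg-1$. The pair $(G,\eta)$ may be random. We assume that its law is invariant under translations by $M\mathbb Z^2$ for some $M$.

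Let $U_{m,y}(x)$ be the number of topplings at $x$ in the stabilization of $\eta+m\mathbb 1_y$. We assume that almost surely each such stabilization takes finitely many topplings.

**Theorem 6** (Random backgrounds and general graphs). *Suppose there is a deterministic, continuous, compactly supported function $v:\mathbb R^2\to[0,\infty]$, infinite exactly at $0$, such that for every compact $C\subset\mathbb R^2\setminus\{0\}$,*
$$\max_{z\in\mathbb Z^2\cap\sqrt m\,C}\Big|\,m^{-1}U_{m,o}(z)-v\big(z/\sqrt m\big)\Big|\longrightarrow0\quad\text{in probability.}\tag{1.2}$$
*Then the limit shape $\overline{\{v>0\}}$ is convex.*

*The hypothesis holds when $G$ is the square lattice and $\eta$ is any stationary ergodic background with values in $\{0,1,2\}$.*

The convergence in the last sentence is a theorem of Bou-Rabee [B21]; the convexity is new. Table 1 compares our results with earlier ones.

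| Growth model | Earlier result on the shape | This paper |
|---|---|---|
| Abelian sandpile | Limit has Lipschitz boundary [AS19] | Lattice convex for all $m$; convex limit |
| Rotor-router aggregation | Disc up to $O(\log m)$ [LP09, LP17] | Lattice convex for all $m$ |
| Divisible sandpile | Disc up to $O(1)$ [LP09] | Lattice convex for all $m$ |
| Sandpile on an ergodic background | Scaling limit exists [B21] | Convex limit |

*Table 1. Single-source growth on $\mathbb Z^2$.*

### 1.4. Key ideas behind the proofs

#### 1.4.1. Cut points and cut sets

The solution of the gasket sandpile rests on [CK20, Lemma 3.1], an application of Dhar's multiplication by identity test [D90] whose use at cut points is credited there to Fairchild, Haim, Setra, Strichartz and Westura. If the two cut vertices of a recurrent cell each topple $k$ more times, then so does every vertex of the cell. Thus the topplings on a cut determine the topplings behind it.

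We use a similar principle, an inequality between two stabilizations. *If one odometer exceeds another by at most $k$ on a cut set, then it does so everywhere on the side of the cut away from its source* (Lemmas 2.1 and 2.4).

The square lattice has no small cuts, so we take the cuts from the dynamics. We grow one cluster from $o$ and a second from $t$, and cut along the sites where the first odometer does not exceed the second. The principle then says that the region where the first is larger is connected. So is the region where the second is larger.

#### 1.4.2. From non-crossing translates to convexity

Two disjoint connected sets in the plane cannot cross. On the other hand, suppose that a cluster has a dent, and slide a copy of it along the chord that spans the dent. Along the top of their union we then see, in order, the original, the copy, the original and the copy. This forces a crossing. With a suitable lattice translation, the argument detects a dent consisting of a single missing site.

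The exact theorems use the cut set principle with $k=0$. For Theorem 6 we take $k$ proportional to $m$. This discards the parts of the clusters that vanish in the scaling limit, and it is the reason the graph need not be planar.

*Remark (related ideas).* The comparisons rely on the least action principle of Fey, Levine and Peres [FLP10]. Planarity was used by Gajardo and Goles [GG06] to rule out crossing gates in sandpiles; see also [A26] for recent work on decision problems for periodic planar piles. Counting the sign components of a difference of two solutions is a classical device for planar elliptic equations, as in [Al87]. Inequality (3.1) with $M=1$ is a one-sided form of the balance condition of Morse and Hedlund [MH40]. The relation between balanced words and digital convexity is developed in [BLPR09]. Lemma 4.2 is the monotonicity found in [AS19], for which we include a short proof.

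In §2 we prove the cut set lemmas. Theorem 5 is proved in §3, Theorems 1, 3 and 4 in §4, and Theorems 2 and 6 in §5. Some remaining problems are collected in §6.

## 2. Cut sets and non-crossing clusters

### 2.1. The three models as growth rules

The models of §1.2 correspond to the following homogeneous rules:
$$\begin{aligned}
\text{abelian sandpile:}\quad & f_{x,e}(b)=\lfloor (b+h)^+/4\rfloor,\\
\text{rotor-router aggregation:}\quad & f_{x,e}(b)=\#\{1\le i\le b-1:\rho_i=e\},\\
\text{divisible sandpile:}\quad & f_{x,e}(b)=(b-1)^+/4 .
\end{aligned}$$
Rotor-router aggregation terminates. Indeed, if a chip visits a site infinitely often, it also visits each neighbor infinitely often, so it cannot remain in a finite occupied set.

In each model, a site that has so far received $b$ has sent at most $f_{x,e}(b)$ in direction $e$. By induction on the number of moves, the amounts received are bounded by every supersolution. The final amounts satisfy (1.1) with equality; for the divisible sandpile one passes to the limit using continuity of $f_{x,e}$. Hence the total amount received is the intake $a$, and the two definitions of $A(m)$ and $S(m)$ agree.

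### 2.2. The cut set lemma

Fix any growth rule. Let $a,u$ be the intake and odometer for mass $m$ at $y$, and let $a',u'$ be those for mass $m'$ at $y'$. Both masses are assumed to stabilize.

**Lemma 2.1** (Cut set lemma). *Let $B\subset\mathbb Z^2$ with $y\notin B$. If $u\le u'$ on $\partial B$, then $a\le a'$ and $u\le u'$ on $B$.*

*Proof.* We first claim that
$$f_{z,e}(a(z))\le f_{z,e}(a'(z))\qquad(z\in\partial B,\ e\in\mathsf E).\tag{2.1}$$
This is clear if $a(z)\le a'(z)$. Otherwise the reverse inequality holds for each $e$. Summing over $e$ and using $u(z)\le u'(z)$ then forces equality for each $e$.

Define $b=\min(a,a')$ on $B$ and $b=a$ off $B$. We show that $b$ is a supersolution for mass $m$ at $y$.

If $b(x)=a(x)$, then $b(x)=\Phi a(x)\ge\Phi b(x)$, because $b\le a$.

Otherwise $x\in B$ and $b(x)=a'(x)$. Every neighbor $z$ of $x$ lies in $B\cup\partial B$. So $f_{z,e}(b(z))\le f_{z,e}(a'(z))$, by the definition of $b$ and by (2.1). Since $x\ne y$,
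$$b(x)=a'(x)\ge\sum_{e}f_{x-e,e}\big(a'(x-e)\big)\ge\sum_e f_{x-e,e}\big(b(x-e)\big)=\Phi b(x).$$

Minimality of $a$ now gives $a\le b$. Thus $a\le a'$ on $B$, and $u\le u'$ on $B$ follows by monotonicity. ∎

**Proposition 2.2.** *Each of the sets $\{u>u'\}$ and $\{a>a'\}$ is either empty, or connected and contains $y$.*

*Proof.* Let $B$ be a connected component of either set. In both cases $u\le u'$ on $\partial B$. If $y\notin B$, Lemma 2.1 contradicts the definition of $B$. ∎

Taking $m'=0$ shows that $A(m)$ and $S(m)$ are connected whenever they are nonempty.

Call two finite sets $A,A'\subset\mathbb Z^2$ **non-crossing** if there are disjoint sets $P\subset A$ and $P'\subset A'$, each connected or empty, such that
$$A\setminus A'\subset P\qquad\text{and}\qquad A'\setminus A\subset P'.$$

**Corollary 2.3.** *Let the rule be $M$-periodic, and let $A$ be $A(m)$ or $S(m)$. Then $A$ and $A+t$ are non-crossing for every $t\in M\mathbb Z^2$.*

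*Proof.* Let $a,u$ correspond to mass $m$ at $o$. By periodicity, mass $m$ at $t$ has intake $a'=a(\cdot-t)$ and odometer $u'=u(\cdot-t)$. For $A=A(m)$ take $P=\{u>u'\}$ and $P'=\{u'>u\}$. For $A=S(m)$ take $P=\{a>a'\}$ and $P'=\{a'>a\}$. Disjointness and the inclusions are immediate. Connectedness is Proposition 2.2, applied in both orders. ∎

### 2.3. Adding the identity

For sandpiles, toppling every vertex $k$ times changes nothing. This gives a version of Lemma 2.1 with a free constant.

We work with a fixed pair $(G,\eta)$ as in Theorem 6, and take $\partial B$ in the graph $G$. The least action principle [FLP10] states that $U_{m,y}$ is the smallest function $U:\mathbb Z^2\to\mathbb N_0$ with
$$\eta+m\mathbb 1_y+\Delta U\le\deg-1.\tag{2.2}$$
It holds on any locally finite graph: a vertex about to topple more than $U(x)$ times, while no other vertex has yet exceeded $U$, would be stable by (2.2).

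**Lemma 2.4.** *Let $U=U_{m,y}$ and $U'=U_{m,y'}$. Let $B$ be a set of vertices with $y\notin B$, and let $k\in\mathbb N_0$. If $U\le U'+k$ on $\partial B$, then $U\le U'+k$ on $B$.*

*Proof.* Let $W=\min(U,U'+k)$ on $B$ and $W=U$ off $B$. Then $0\le W\le U$.

If $W(x)=U(x)$, then $\Delta W(x)\le\Delta U(x)$, so $W$ satisfies (2.2) at $x$.

Otherwise $x\in B$ and $W(x)=U'(x)+k$, while $W\le U'+k$ at every neighbor of $x$. Hence $\Delta W(x)\le\Delta U'(x)\le\deg(x)-1-\eta(x)$. Since $x\ne y$, this is again (2.2).

The least action principle gives $U\le W$. ∎

## 3. Periodic growth rules: Proof of Theorem 5

This section is purely geometric. We assume that $A\subset\mathbb Z^2$ satisfies:

> $(\mathrm{NC}_M)$ The set $A$ is finite, nonempty and connected, and $A$ and $A+t$ are non-crossing for every $t\in M\mathbb Z^2$.

By §2.2, every nonempty cluster of an $M$-periodic rule has this property. The property is preserved when $A$ is rotated by a right angle or reflected in a coordinate axis.

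We use the following consequence of the Jordan curve theorem.

> **(J)** Let $z_1,z_2,z_3,z_4$ be distinct points lying in this order on the boundary line of a closed half-plane. Then every path in the half-plane from $z_1$ to $z_3$ meets every path in the half-plane from $z_2$ to $z_4$.

### 3.1. The top profile

Since $A$ is connected, the columns that it meets form an integer interval $[l,r]$. Define the **top profile**
$$H(i)=\max\{j:(i,j)\in A\}\qquad(l\le i\le r).$$

**Lemma 3.1** (Four columns). *Let $p$ be a positive multiple of $M$, and let $l\le i<j\le r-p$. Then*
$$H(j+p)-H(j)\ \le\ H(i+p)-H(i)+M.\tag{3.1}$$

*Proof.* If (3.1) fails, there is a multiple $q$ of $M$ such that
$$H(i+p)-H(i)<q<H(j+p)-H(j).$$
Put $A'=A+(p,q)$, and let $P,P'$ be as in the definition of non-crossing. Let $z_1,z_2,z_3,z_4$ be the highest points of $A\cup A'$ in the columns
$$l<i+p<j+p<r+p.$$

- Column $l$ does not meet $A'$, so $z_1\in A\setminus A'$.
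- In column $i+p$, the top of $A'$ has height $H(i)+q>H(i+p)$, so $z_2\in A'\setminus A$.
- In column $j+p$, the top of $A'$ has height $H(j)+q<H(j+p)$, so $z_3\in A\setminus A'$.
- Column $r+p$ does not meet $A$, so $z_4\in A'\setminus A$.

Thus there is a lattice path in $P$ from $z_1$ to $z_3$, and a lattice path in $P'$ from $z_2$ to $z_4$. They have no common vertex, so they are disjoint as plane curves.

Extend both paths vertically upward from their endpoints to a horizontal line above $A\cup A'$. The four added segments lie in different columns. The segment from $z_n$ contains no other vertex of $A\cup A'$, so it meets the two lattice paths only at $z_n$. The extended paths are therefore disjoint, which contradicts (J). ∎

### 3.2. Distance to the convex hull

Let $\widehat H:[l,r]\to\mathbb R$ be the least concave majorant of $H$. Its graph is the upper boundary of $\operatorname{conv}(A)$. At integer arguments put $g=\widehat H-H\ge0$. Then $g(l)=g(r)=0$, and $\widehat H$ is affine between consecutive zeros of $g$.

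**Lemma 3.2.** *Let $i<k$ be consecutive zeros of $g$, and let $p$ be a multiple of $M$ with $0<p<k-i$. Then*
$$g(i+p)+g(k-p)\le M.\tag{3.2}$$

*Proof.* Lemma 3.1 with $j=k-p$ gives
$$H(k)-H(k-p)\le H(i+p)-H(i)+M.$$
Since $\widehat H$ is affine on $[i,k]$, we have $\widehat H(k)-\widehat H(k-p)=\widehat H(i+p)-\widehat H(i)$. Subtracting, and using $g(i)=g(k)=0$, gives $g(k-p)\le -g(i+p)+M$. ∎

*Proof of Theorem 5.* We may assume that $A$ has at least two points. Let $z$ be a boundary point of $\operatorname{conv}(A)$. After a rotation or reflection, $z=(\xi,\widehat H(\xi))$ with $i\le\xi\le k$, where $i<k$ are consecutive zeros of $g$ and the slope of $\widehat H$ on $[i,k]$ lies in $[-1,1]$.

Choose $p\in M\mathbb N_0$ with $i+p\le\xi<i+p+M$. Then $g(i+p)\le M$: either $i+p\in\{i,k\}$, or Lemma 3.2 applies. The point $(i+p,H(i+p))$ belongs to $A$. It differs from $z$ by less than $M$ horizontally and by at most $2M$ vertically. ∎

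## 4. Homogeneous growth rules: Proofs of Theorems 1, 3, and 4

When $M=1$, inequality (3.2) leaves no room for a missing site along the boundary of the hull.

**Proposition 4.1.** *Let $A$ satisfy $(\mathrm{NC}_1)$, and let $z$ be a lattice point of $\operatorname{conv}(A)$ that is not in $A$. Then $z$ lies strictly between two points of $A$ in its column, and strictly between two points of $A$ in its row.*

*Proof.* We claim that $g(j)<1$ for every $j$. If $g(j)>0$, then $j$ lies strictly between two consecutive zeros $i<k$ of $g$. Lemma 3.2 with $p=j-i$ gives
$$g(j)+g(i+k-j)\le1.$$
The integer $i+k-j$ also lies strictly between $i$ and $k$. Hence $g(i+k-j)>0$, and the claim follows.

Write $z=(j,n)$. Then $n\le\widehat H(j)<H(j)+1$, so $n\le H(j)$. As $z\notin A$, there is a point of $A$ strictly above $z$ in its column. The other three directions follow by rotating $A$. ∎

It remains to exclude missing sites in the interior. We do this separately for rotors and for sandpiles.

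### 4.1. Rotor-router aggregation

*Proof of Theorem 3.* We use induction on $m$. The set $S(1)=\{o\}$ is lattice convex. Suppose that $S(m-1)$ is lattice convex, and write $S(m)=S(m-1)\cup\{y\}$, where $y$ is the site at which the $m$th chip settles.

Suppose that $z$ is a lattice point of $\operatorname{conv}(S(m))$ outside $S(m)$. By Corollary 2.3 and Proposition 4.1, $z$ lies strictly between a pair of points of $S(m)$ in its column, and strictly between a pair in its row. These two pairs are disjoint, so one of them does not contain $y$. Hence
$$z\in\operatorname{conv}(S(m-1))\cap\mathbb Z^2=S(m-1),$$
a contradiction.

Finally, $S(m)$ is connected by Proposition 2.2, and has no holes by §1.1. ∎

### 4.2. Abelian and divisible sandpiles

One chip can add many sites to a sandpile cluster, so we replace the induction by a reflection argument.

**Lemma 4.2** (cf. [AS19]). *Suppose that $f_{x,e}$ depends on neither $x$ nor $e$, and let $a$ be the intake for mass $m$ at $o$. Then for each $i$, the function $j\mapsto a(i,j)$ is even, and is nonincreasing for $j\ge0$.*

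*Proof.* Evenness follows from the symmetry of the rule. Fix an integer $c\ge0$ and let $R(i,j)=(i,2c+1-j)$. Then $a\circ R$ is the intake for mass $m$ at $Ro$. By Proposition 2.2, the set $P=\{a>a\circ R\}$ is empty, or connected and contains $o$.

The set $P$ cannot contain both $x$ and $Rx$. Every edge leaving the half-plane $\{j\le c\}$ joins such a pair. Hence $P\subset\{j\le c\}$. In particular $(i,c+1)\notin P$, which says that $a(i,c+1)\le a(i,c)$. ∎

*Proof of Theorems 1 and 4.* Let $A$ be $A(m)$ or $S(m)$, and assume that it is nonempty. If $x\in A$ and $a(x')\ge a(x)$, then $x'\in A$. So Lemma 4.2 shows that $A$ meets each column in an interval.

By Corollary 2.3 and Proposition 4.1, a lattice point of $\operatorname{conv}(A)$ outside $A$ would lie between two points of $A$ in its column. There is therefore no such point. ∎

## 5. Scaling limits: Proofs of Theorems 2 and 6

### 5.1. The single-source sandpile

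Let $h=0$, and let $s_m$ be the final configuration. We use two published results.

- There is a constant $C_0$ such that $S(m)$ lies in the disc of radius $C_0\sqrt m$ about $o$ for all $m$ [LP09].
- Let $\bar s_m(x)$ be the value of $s_m$ at the lattice point nearest to $\sqrt m\,x$. Then $\bar s_m$ converges weak-$*$ in $L^\infty(\mathbb R^2)$ to a function $s$ with $\int s=1$ [PS13].

We also use an elementary fact. If compact convex sets $K_m$ converge to $K$ in the Hausdorff metric, then each compact subset of the interior of $K$ lies in $K_m$ for all large $m$.

*Proof of Theorem 2.* For $m\ge4$ put $K_m=m^{-1/2}\operatorname{conv}(A(m))$. These sets are nonempty, convex and uniformly bounded. By the Blaschke selection theorem, every subsequence has a further subsequence converging to a compact convex set $K$. We identify $K$, working along this subsequence.

The configuration $s_m$ vanishes outside $S(m)=A(m)\cup\partial A(m)$. Hence $s=0$ almost everywhere outside $K$. Since $\int s=1$, the set $K$ has positive area, and so it is the closure of its interior.

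Let $Q$ be a closed axis-parallel square in the interior of $K$, and put $Q_m=\sqrt m\,Q\cap\mathbb Z^2$. For large $m$ we have $Q\subset K_m$. By Theorem 1, every site of $Q_m$ then topples.

Fix an order of topplings, and consider an edge with both ends in $Q_m$. The end whose last toppling comes first later receives a chip along this edge, and keeps it. Heights are nonnegative, so $\sum_{x\in Q_m}s_m(x)$ is at least the number of such edges, which is $(2+o(1))\,m\operatorname{area}(Q)$. Therefore $\int_Qs\ge2\operatorname{area}(Q)$.

It follows that $s\ge2$ almost everywhere on $K$. So $K$ is the essential support of $s$, whatever the subsequence, and $K_m\to K$ along the full sequence.

By symmetry $K=-K$, so $0$ is an interior point of $K$. Given $\epsilon$, we thus have
$$(1-\epsilon)K\subset K_m\subset(1+\epsilon/2)K$$
for all large $m$. The first inclusion and Theorem 1 give the inner bound. The second gives the outer bound, since every point of $S(m)$ is within distance $1$ of $A(m)$. ∎

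### 5.2. Random backgrounds and general graphs

Assume the hypothesis of Theorem 6, and put $K=\overline{\{v>0\}}$. This is a compact set containing a neighborhood of $0$. We first pass Lemma 2.4 to the limit.

**Lemma 5.1.** *Let $t\in\mathbb R^2\setminus\{0\}$ and $w=v-v(\cdot-t)$. Then the open sets $\{w>0\}$ and $\{w<0\}$ are connected.*

*Proof.* The function $w:\mathbb R^2\to[-\infty,\infty]$ is continuous, with $w(0)=\infty$ and $w(t)=-\infty$. Suppose that $\{w>0\}$ has a component $C$ that does not contain $0$. Then $C$ is bounded and open, and $w$ vanishes on its topological boundary. In particular $\overline C$ contains neither $0$ nor $t$. Fix $x\in C$ and put $\epsilon=w(x)/3$.

Choose $t_m\in M\mathbb Z^2$ with $t_m/\sqrt m\to t$. By translation invariance, $U_{m,t_m}(t_m+\cdot)$ has the same law as $U_{m,o}$. Hence (1.2) implies that
$$m^{-1}\big(U_{m,o}(z)-U_{m,t_m}(z)\big)-w(z/\sqrt m)\longrightarrow0$$
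in probability, uniformly over lattice points $z$ with $z/\sqrt m$ in a fixed small neighborhood of $\overline C$.

Let $B_m=\sqrt m\,C\cap\mathbb Z^2$, which does not contain $o$. If $z\in\partial B_m$, then $z/\sqrt m$ is within distance $L/\sqrt m$ of the boundary of $C$. So, with probability tending to $1$, both of the following hold:

- $U_{m,o}\le U_{m,t_m}+\lceil\epsilon m\rceil$ on $\partial B_m$;
- $U_{m,o}>U_{m,t_m}+2\epsilon m$ at a lattice point nearest to $\sqrt m\,x$.

For large $m$ this lattice point lies in $B_m$, which contradicts Lemma 2.4 with $k=\lceil\epsilon m\rceil$.

Thus $\{w>0\}$ is connected. Applying this with $-t$ in place of $t$, and translating by $t$, shows that $\{w<0\}$ is connected. ∎

**Lemma 5.2.** *Every supporting line of $K$ meets $K$ in a point or a segment.*

*Proof.* Suppose that a supporting line $\ell$ does not. Identify $\ell$ with $\mathbb R$. The compact set $K\cap\ell$ then contains points $\alpha<\beta$ with no point of $K$ between them. Let $t$ be the vector that translates $\ell$ along itself by $\tau=(\beta-\alpha)/2$, and put
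$$z_1=\min(K\cap\ell),\qquad z_2=\alpha+\tau,\qquad z_3=\beta,\qquad z_4=\max(K\cap\ell)+\tau .$$
Then $z_1<z_2<z_3<z_4$. Moreover $z_1,z_3\in K\setminus(K+t)$ and $z_2,z_4\in(K+t)\setminus K$. Both $K$ and $K+t$ lie in the same closed half-plane bounded by $\ell$.

Choose disjoint open discs $D_n$ centered at the points $z_n$, such that $D_1,D_3$ miss $K+t$ and $D_2,D_4$ miss $K$. With $w$ as in Lemma 5.1, we have $w=v$ on $D_1\cup D_3$ and $w=-v(\cdot-t)$ on $D_2\cup D_4$. By the definition of $K$, there are points $y_n\in D_n$ with $w(y_1),w(y_3)>0$ and $w(y_2),w(y_4)<0$.

By Lemma 5.1 there is a path from $y_1$ to $y_3$ in $\{w>0\}\subset K$, and a path from $y_2$ to $y_4$ in $\{w<0\}\subset K+t$. These paths are disjoint. The first avoids $D_2\cup D_4$, and the second avoids $D_1\cup D_3$. Adding the straight segments from $y_n$ to $z_n$ therefore gives two disjoint paths in the half-plane, contrary to (J). ∎

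*Proof of Theorem 6.* Every boundary point of $\operatorname{conv}(K)$ lies on a supporting line $\ell$, and $\ell\cap\operatorname{conv}(K)=\operatorname{conv}(\ell\cap K)$. By Lemma 5.2, the boundary of $\operatorname{conv}(K)$ is contained in $K$.

Next let $0<\lambda<1$ and $m'=\lfloor\lambda^2m\rfloor$. The least action principle gives $U_{m',o}\le U_{m,o}$. Evaluating near $\lambda\sqrt m\,x$ and using (1.2), we obtain
$$v(\lambda x)\ge\lambda^2v(x)\qquad(x\ne0).$$
So $K$ is star-shaped about $0$. Every point of $\operatorname{conv}(K)$ lies on a segment from $0$ to the boundary of $\operatorname{conv}(K)$. Hence $K=\operatorname{conv}(K)$.

It remains to verify the hypothesis on the square lattice, for a stationary ergodic $\eta$ with values in $\{0,1,2\}$. By comparison with the constant background $2$, the firing set has radius $O(\sqrt m)$ [FLP10]. Bou-Rabee [B21] proved that for such backgrounds the rescaled odometers converge almost surely, locally uniformly on $\mathbb R^2\setminus\{0\}$, to a deterministic continuous function $v$ with bounded support. We need only check that $v(x)\to\infty$ as $x\to0$.

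Let $\mathfrak a$ be the potential kernel of $\mathbb Z^2$, so that $\Delta\mathfrak a=4\cdot\mathbb 1_o$ and $\mathfrak a(z)=\frac2\pi\log|z|+O(1)$ for $z\ne o$ [LL10]. By (2.2), $\Delta U_{m,o}\le3-m\mathbb 1_o$. Hence
$$U_{m,o}(z)+\tfrac m4\,\mathfrak a(z)-\tfrac34|z|^2$$
is superharmonic. The minimum principle in the disc of radius $\sqrt m$, together with $U_{m,o}\ge0$, gives
$$U_{m,o}(z)\ge\frac m{2\pi}\log\frac{\sqrt m}{|z|}-C_1m\qquad(0<|z|\le\sqrt m)$$
for an absolute constant $C_1$. Thus $v(x)\ge\frac1{2\pi}\log\frac1{|x|}-C_1$ for $0<|x|<1$, as required. ∎

## 6. Open questions

*The exact limit shape.* Theorem 2 shows that $K$ is convex, but does not identify it.

**Open Question 1.** Which directions are normal to a flat side of $K$? Does the boundary of $K$ contain a strictly convex arc?

*Higher dimensions.* The results of §2 hold on $\mathbb Z^d$ with the same proofs. Our route to convexity passes through (J), which has no analogue for $d\ge3$.

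**Open Question 2.** Is the limit shape of the single-source sandpile on $\mathbb Z^d$ convex for $d\ge3$?

*The interior of the cluster.* Proposition 4.1 applies to every homogeneous rule, but we excluded holes using special features of the three models. Our arguments also concern the support of the odometer, and not its higher level sets.

**Open Question 3.** Can the cluster of a homogeneous growth rule have a hole? For the abelian sandpile, are all the sets $\{v\ge c\}$, $c>0$, convex?
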